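# Quasiregular mappings from the Heisenberg group to closed contact 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed 3-manifolds carry a contact structure that receives a nonconstant quasiregular mapping from the Heisenberg group $\mathbb H$. They are the orientable manifolds with geometry $S^3$, $S^2\times\mathbb R$ or Nil. The main construction is an analogue of the Zorich mapping: a quasiregular mapping of $\mathbb H$ onto $\mathbb H\setminus\{0\}$. It is assembled from lifts of mappings of surfaces, although no such mapping can be equivariant under the vertical translations. A cup product obstruction excludes the 3-torus with every contact structure, in spite of the slow growth of its fundamental group.

## 1. Introduction

A closed Riemann surface receives a nonconstant holomorphic mapping from $\mathbb C$ exactly when it is a sphere or a torus. In higher dimensions one asks the same question for quasiregular mappings from $\mathbb R^n$. By Jormakka's theorem [18] and geometrization, the closed orientable targets for $n=3$ are those with geometry $S^3$, $S^2\times\mathbb R$ or $\mathbb E^3$. The second case rests on Zorich's analogue of the exponential function, which maps $\mathbb R^3$ onto $\mathbb R^3\setminus\{0\}$ [26].

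For contact and CR manifolds of dimension 3, the model space is the Heisenberg group $\mathbb H$. Its quasiregular mappings were studied by Heinonen and Holopainen [14] and by Dairbekov [3]. Call a contact 3-manifold *elliptic* if it receives a nonconstant quasiregular mapping from $\mathbb H$. Fässler, Lukyanenko and Tyson took up the problem of finding the elliptic manifolds [6]. They proved that the fundamental group has growth of order at most 4, and they treated link complements.

For closed manifolds their theorem leaves four geometries. Two of these, $S^3$ and Nil, occur for elementary reasons. The other two lead to questions which, to our knowledge, have remained open. Can a nonconstant quasiregular mapping of $\mathbb H$ into itself omit a point? Is the 3-torus elliptic? The closest earlier result on the second question is that $\mathbb H$ is not quasiconformally homeomorphic to the universal cover of the standard contact torus [5]. See [21] for other obstructions to quasiconformal homeomorphisms.

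We start from an idea of Tang [25]. On a contact circle bundle, equivariant quasiconformal homeomorphisms are lifts of area-preserving mappings of the orbit surface, and mappings which break the symmetry can do better than all of these lifts. In our problem, a nonconstant mapping equivariant under the vertical translations omits nothing (Proposition 3.1). So we use symmetries that exist only near certain curves and surfaces. Near a curve, lifting an area-preserving mapping makes a branched covering quasiregular (Proposition 3.3). Near a surface, the matching of two coverings reduces to a two-dimensional problem (Lemma 4.3).

In this way we construct a quasiregular mapping of $\mathbb H$ onto $\mathbb H\setminus\{0\}$ (Theorem 4.4), so the first answer is yes. We then prove that triple cup products vanish on a closed elliptic manifold (Theorem 5.2), so the second answer is no. It follows that **a closed orientable 3-manifold has an elliptic contact structure if and only if its geometry is $S^3$, $S^2\times\mathbb R$ or Nil** (Theorem 6.1).

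The use of threefold coverings goes back to Hilden [15] and Berstein–Edmonds [1], and for contact coverings of $S^3$ to Giroux [10]. The rescaling argument in Section 5 follows the Euclidean work of Bonk–Heinonen [2], Prywes [22] and Heikkilä–Pankka [13].

## 2. Quasiregular Mappings and Convex Surfaces

Let $\mathbb H=\mathbb C\times\mathbb R$, with $z=x+iy$ and product $(z,t)(z',t')=(z+z',\,t+t'-\frac12\operatorname{Im}\bar zz')$. The form and vector fields
$$\theta=dt+\tfrac12(x\,dy-y\,dx),\qquad X=\partial_x+\tfrac y2\partial_t,\quad Y=\partial_y-\tfrac x2\partial_t,\quad T=\partial_t$$
are left invariant. Declaring $X,Y$ orthonormal gives the Carnot–Carathéodory distance $d$. The dilations are $\delta_r(z,t)=(rz,r^2t)$.

Let $N$ be a connected 3-manifold with a smooth contact plane field $\xi$, not necessarily coorientable, and a smooth metric on $\xi$.

**Definition 2.1.** A continuous mapping $f:\mathbb H\to N$ is *$K$-quasiregular* if the distributional derivatives $Xf,Yf$, taken in charts, are in $L^4_{\rm loc}$, lie in $\xi$ almost everywhere, and define a linear map $D_Hf$ with
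$$\|D_Hf\|^2\le K|\det D_Hf|\quad\text{almost everywhere}.$$

In Darboux charts these are locally the mappings with bounded distortion of [3]. In particular they are Pansu differentiable almost everywhere [3]. For the equivalent metric definition see [6], [12]. For closed $N$, ellipticity does not depend on the metric. Since $\mathbb H$ is simply connected, ellipticity passes to covering spaces.

**Theorem 2.2** (Fässler–Lukyanenko–Tyson [6]). *If $N$ is closed and the growth function of $\pi_1(N)$ is at least $cR^k$ for some $c>0$ and $k>4$, then $N$ is not elliptic.*

We next recall the contact topology we need. Until the end of Section 4, contact structures are cooriented.

A closed oriented surface $\Sigma$ is *convex* if a contact vector field is transverse to it. In a collar given by the flow, the structure is the kernel of an *invariant form*
$$u\,ds+\mu, \tag{2.1}$$
where $u$ is a function and $\mu$ is a 1-form on $\Sigma$. The *dividing set* is $\Gamma=\{u=0\}$. We call the pair $R_\pm=\{\pm u\ge0\}$ the *division* of $\Sigma$.

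A *cobordism* is a compact contact 3-manifold whose boundary is convex and is split into an incoming and an outgoing part. We regard cobordisms up to diffeomorphism and up to deformations that keep the boundary convex with fixed division. For closed manifolds this relation is contactomorphism, by Gray's theorem. A *trivial* cobordism is $\Sigma\times[0,1]$ with a form (2.1).

**Theorem 2.3** (Giroux [8], [9]).

*(i) Two invariant contact forms with the same orientation and division are joined by a path of such forms.*

*(ii) A contact structure on $\Sigma\times[0,1]$ is trivial if all levels are convex with the same division.*

*(iii) Cobordisms can be glued by a diffeomorphism preserving orientation and division. The result is unchanged by isotopy of the gluing map through such diffeomorphisms, and by insertion of a trivial cobordism.*

We also use contact handles [8], [20]. A *0-handle* is a tight ball with convex boundary, which is unique by [4]. A *1-handle* is attached at two points of the dividing set, called its *feet*, and adds a band to each of $R_\pm$. The feet may slide along the dividing set. The number of dividing curves rises by one if the feet are on the same curve, and drops by one otherwise. A 0-handle cancels a 1-handle having exactly one foot on it. A *2-handle* is a 1-handle seen from the outgoing boundary.

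A *bypass* is attached along an arc meeting $\Gamma$ in its two ends and in one interior point. It consists of a 1-handle with feet at the ends of the arc, followed by a 2-handle [20].

**Theorem 2.4** (Honda [16], [17]).

*(i) Give $\mathbb R_x\times(\mathbb R^2/\mathbb Z^2)_{y,\tau}$ the form $d\tau+x\,dy$, and perturb the tori $x=0$ and $x=1$ to convex tori with two dividing curves each. The cobordism between them, a basic slice, is a single bypass. The ends of its arc lie on the same dividing curve.*

*(ii) Suppose that an attaching arc cuts off a half-disc between two consecutive intersections with $\Gamma$, on the side for which the bypass creates no new dividing curve. Then the bypass is a trivial cobordism.*

## 3. Equivariant Quasiregular Mappings

We first see what Tang's reduction says about the omitted values of an equivariant mapping.

**Proposition 3.1.** *Let $f:\mathbb H\to\mathbb H$ be nonconstant and quasiregular. Suppose that $f(z,t+s)=f(z,t)\cdot(0,cs)$ for a constant $c$. Then $f$ is onto.*

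*Proof.* Write $f=(F(z),\,ct+h(z))$. The Pansu differential is a homomorphism taking $T$ to $cT$, so $\det DF=c$ almost everywhere. Hence $\|DF\|^2\le K|c|$. It follows that $c\neq0$, and that $F$ or $\bar F$ is a Lipschitz quasiregular mapping of the plane.

By Stoilow factorization it equals $\Phi\circ\phi$, with $\Phi$ entire and $\phi$ quasiconformal. Since $\phi^{-1}$ has polynomial growth, $\Phi$ is a nonconstant polynomial. So $F$ is onto, and $f$ maps each vertical line onto a vertical line. ∎

The reduction remains useful near a transverse curve. Let $\pi:M\to N$ be a smooth orientation-preserving branched covering of compact oriented 3-manifolds, with critical set $C$. We assume that $\pi$ embeds $C$, and that along each component of $C$
$$\pi(z,t)=(z^2,t) \tag{3.1}$$
in suitable tubular coordinates. Let $\alpha$ be a positive contact form on $N$. We call $\pi$ *transverse* if $\pi(C)$ is transverse to $\ker\alpha$.

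The following construction is due to Gonzalo [11].

**Lemma 3.2.** *Let $\pi$ be transverse, and let $\beta$ be a 1-form with $\pi^*\alpha\wedge d\beta>0$ along $C$. Then $\pi^*\alpha+\epsilon\beta$ is a contact form for small $\epsilon>0$. Its deformation class does not depend on $\beta$ or $\epsilon$. It is also unchanged when $\alpha$ is deformed with $\pi$ remaining transverse.*

*Proof.* The 3-form to be checked is
$$\pi^*(\alpha\wedge d\alpha)+\epsilon(\pi^*\alpha\wedge d\beta+\beta\wedge\pi^*d\alpha)+O(\epsilon^2).$$
The first term is nonnegative, and positive off $C$. Along $C$ the map $\pi$ has rank one, so $\pi^*d\alpha=0$ there. Thus the coefficient of $\epsilon$ is positive near $C$, which proves the first assertion. The argument is uniform in compact families, and the condition on $\beta$ is convex. ∎

We call this the *lifted structure*. Suppose that $\pi=g\times\mathrm{id}$ on a collar where $\alpha$ has the form (2.1). Transversality then means that no critical value of $g$ lies on the dividing set. We take $\beta$ invariant on the collar and supported near $C$. The lifted structure is then invariant there, and its division is the preimage of the division below.

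**Proposition 3.3.** *Let $M,N$ be closed and let $\pi$ be transverse. For a representative of the lifted structure, $\pi$ is homotopic to a Lipschitz branched covering $f$ which is a local contactomorphism off $C$. The differential of $f$ and its inverse are uniformly bounded off $C$.*

*Proof.* By the neighborhood theorem for transverse knots [7], an isotopy of $N$ fixing $\pi(C)$ brings the contact structure to
$$\ker\bigl(dt+\tfrac12\rho^2d\vartheta\bigr)$$
near $\pi(C)$. Here $(\rho e^{i\vartheta},t)$ are the target coordinates in (3.1), suitably oriented. By Lemma 3.2 we may assume that $\alpha$ has this form.

With $z=re^{i\varphi}$ we have $\pi^*\alpha=dt+r^4d\varphi$. Take $\beta=\chi(r)r^2d\varphi$, where $\chi$ is a cut-off function equal to 1 near 0. The lifted form is
$$dt+h(r)\,d\varphi,\qquad h=r^4+\epsilon\chi r^2,$$
and $h'>0$ for $r>0$ when $\epsilon$ is small.

The disc mapping $re^{i\varphi}\mapsto\sqrt{h(r)}\,e^{2i\varphi}$ pulls the area form $\rho\,d\rho\wedge d\vartheta$ back to $dh\wedge d\varphi$. Its lift
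$$f(re^{i\varphi},t)=\bigl(\sqrt{h(r)}\,e^{2i\varphi},\,t\bigr) \tag{3.2}$$
satisfies $f^*\alpha=dt+h\,d\varphi$. It agrees with $\pi$ where $\chi=0$, and we put $f=\pi$ outside the tubes. Near the axis $\sqrt h=r\sqrt{\epsilon+r^2}$, which gives the bounds on the differential. ∎

*Remark.* Near the axis, (3.2) is a version of the winding mapping of [14]. The mapping $f$ has bounded length distortion, so it is quasiregular in both the analytic and the metric sense.

## 4. A Mapping Which Omits a Point

Let $\Lambda\subset\mathbb H$ be the lattice generated by $(1,0)$ and $(i,0)$, and put
$$M=\Lambda\backslash\mathbb H,\qquad N_0=(\mathbb H\setminus\{0\})/\langle\delta_2\rangle .$$
The form $\theta$ takes the value $2t$ on the generator of the dilations. So $N_0$ is $S^2\times S^1$ with an invariant structure, and its division consists of the two hemispheres $D_\pm$. We shall construct a transverse covering $M\to N_0$ whose lifted structure is $\ker\theta$.

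**Definition 4.1.** Let $\Sigma$ be a convex surface. An orientation-preserving branched covering $g:\Sigma\to S^2$ is *admissible* if it has degree 3, its critical points are simple, its critical values avoid the equator, and $g^{-1}(D_\pm)=R_\pm$.

A cobordism $W$ from $\Sigma_0$ to $\Sigma_1$ *joins* admissible coverings $g_0$ and $g_1$ if it is the lifted structure of a transverse covering of a trivial cobordism of $S^2$, and this covering is $g_j\times\mathrm{id}$ on invariant collars of the two ends.

At each critical point we fix coordinates in which $g$ is $z\mapsto z^2$. Diffeomorphisms of $S^2$ matching critical values will be chosen to respect these coordinates, so that their lifts are smooth.

**Lemma 4.2.** *Let $W$ consist of one 1-handle attached to $\Sigma_0$, and let $g_0$ be admissible. Suppose that the feet lie on different dividing curves, or on one curve on which $g_0$ has degree at least 2. Then $W$ joins $g_0$ to an admissible covering $g_1$. The invariant form on the initial collar of $S^2$ can be prescribed.*

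*Proof.* Slide the feet $p,q$ until they lie over the same point $e$ of the equator. Let $o$ be the third point over $e$.

Let $B=\{|z|^4+t^2\le1\}\subset\mathbb H$. The dilation field is transverse to $\partial B$ and tangent to the vertical diameter, and the dividing set is $\{t=0\}$. Attach $B$ to the top of $S^2\times[0,1]$ by a 1-handle with one foot at $e$. The two handles cancel, so the resulting cobordism $V$ is trivial.

We cover $V$ piece by piece. Over $S^2\times[0,1]$ use $g_0\times\mathrm{id}$. Over $B$ use one copy of $B$ together with
$$\widetilde B=\{|z|^8+t^2\le1\},\qquad (z,t)\mapsto(z^2,t).$$
Over the 1-handle use three copies of it. Two of them connect $p$ and $q$ to $\widetilde B$, and the third connects $o$ to the copy of $B$.

This covering is transverse. The contact vector field along the top of $V$ is the original one away from the 1-handle and its feet. It is therefore tangent to all branch curves there. So the covering has the form $g_1\times\mathrm{id}$ near the top, with $g_1$ admissible.

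On $\widetilde B$ we can take $\beta=k(r,t)\,d\varphi$. The lifted form is then $dt+h(r,t)\,d\varphi$, with $h/r^2$ smooth and positive, and $h_r>0$ for $r>0$. The map
$$(re^{i\varphi},t)\mapsto\bigl(\sqrt{2h}\,e^{i\varphi},t\bigr)$$
is a contact embedding into $\mathbb H$. Hence $\widetilde B$ is tight, and it is a 0-handle.

The copy of $B$ cancels the handle at $o$, and $\widetilde B$ cancels the handle at $p$. What remains is one 1-handle with feet at $p$ and $q$. This is $W$. ∎

Reversing the direction of both cobordisms gives the corresponding statement for a 2-handle, with the covering prescribed at the outgoing end.

**Lemma 4.3.** *Suppose that $R_\pm\subset\Sigma$ are both pairs of pants, or both tori with one hole. Then any two admissible coverings $g,g'$ of $\Sigma$ satisfy*
$$g'=b\circ g\circ\phi. \tag{4.1}$$
*Here $b$ is an orientation-preserving diffeomorphism of $S^2$ preserving $D_\pm$, and $\phi$ is isotopic to the identity through diffeomorphisms preserving $R_\pm$.*

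*Proof.* In the first case each of the three dividing curves has degree 1. In the second case the single dividing curve has degree 3. After an isotopy of $\Sigma$, we may therefore assume that $g=g'$ near $\Gamma$. It suffices to work on $R=R_+$ or $R_-$, relative to the boundary.

Since $\chi(R)=-1$, there are four critical values in the disc $D=g(R)$. Label the sheets by the common fiber over a point of $\partial D$. Each covering is described by four transpositions generating $S_3$, and the two quadruples have the same product.

The classical theorem of Clebsch and Hurwitz says that the braid group is transitive on such quadruples with a given product; see [1]. Thus $g'=b_1\circ g\circ\phi_1$, with $b_1$ and $\phi_1$ the identity near the boundary.

Call a mapping class of $R$, relative to $\partial R$, *liftable* if it has a representative $\phi_2$ with $g\phi_2=b_2g$ for a diffeomorphism $b_2$ of $D$. These classes form a group. We claim that it is the whole mapping class group.

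An arc joining two critical values with the same transposition lifts to a closed curve and an arc. The half twist about it lifts to the Dehn twist about the closed curve, composed with a map supported in a disc. So this Dehn twist is liftable.

For a pair of pants, transitivity lets us describe the same covering $g$ by
$$(ij),(ij),(jk),(jk)$$
for any ordering $i,j,k$ of the sheets. The arc between the first two values lifts to a curve parallel to the boundary circle of sheet $i$. Thus the three boundary twists are liftable, and they generate the mapping class group.

For a torus with one hole, we can describe $g$ by
$$(ij),(ij),(ij),(jk).$$
The arcs between the first and second values and between the second and third values lift to curves meeting once. The twists about these curves generate the mapping class group. This proves the claim.

Now choose $\phi_2$ in the class of $\phi_1^{-1}$. Then $g'=(b_1b_2^{-1})\circ g\circ(\phi_2\phi_1)$, which is (4.1). ∎

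**Theorem 4.4.** *There is a quasiregular mapping $Z:\mathbb H\to\mathbb H$ whose image is $\mathbb H\setminus\{0\}$. It satisfies*
$$Z(\gamma p)=\delta_2^{\,n}Z(p) \tag{4.2}$$
*for every $\gamma\in\Lambda$ with $x$-coordinate $n$.*

*Proof.* We first cut $M$ into four handles. Put $\tau=t-xy/2$, so that $\theta=d\tau+x\,dy$. The action of $\Lambda$ is generated by the unit translations in $y$ and $\tau$ and by
$$(x,y,\tau)\mapsto(x+1,\,y,\,\tau-y).$$
Perturb the torus $x=0$ in $M$ to a convex torus $\Sigma_0$ with two dividing curves. By Theorem 2.4(i), cutting along $\Sigma_0$ leaves one bypass whose arc has both ends on the same curve.

Follow this bypass by a trivial one, as in Theorem 2.4(ii). Choose its arc to start on one dividing curve, cross that curve again after cutting off a half-disc, and end on the other curve. Then $M$ is obtained from
$$\Sigma_0\xrightarrow{\ 1\text{-handle}\ }\Sigma_1\xrightarrow{\ 2\text{-handle}\ }\Sigma_2\xrightarrow{\ 1\text{-handle}\ }\Sigma_3\xrightarrow{\ 2\text{-handle}\ }\Sigma_4 \tag{4.3}$$
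by identifying $\Sigma_4$ with $\Sigma_0$.

The surfaces $\Sigma_0$ and $\Sigma_2$ are tori divided into two annuli. The surface $\Sigma_1$ has three dividing curves, and its $R_\pm$ are pairs of pants. The surface $\Sigma_3$ has one dividing curve, and its $R_\pm$ are tori with one hole.

View each of the four handles as a 1-handle on the adjacent torus. Counting dividing curves shows that each handle adjacent to $\Sigma_1$ has both feet on one curve. Each handle adjacent to $\Sigma_3$ has its feet on different curves.

The transpositions $(12),(12),(23)$ describe a covering of a disc by an annulus, with boundary degrees 1 and 2. Two copies give an admissible covering of the torus, with degree 2 on either prescribed dividing curve. Choose such coverings $g_0$ on $\Sigma_0$ and $g_2$ on $\Sigma_2$. In each case put degree 2 on the curve carrying the feet of the handle adjacent to $\Sigma_1$.

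Lemma 4.2 now applies to all four handles, starting from the tori. We use the same invariant form on the two sides of each torus, so the coverings fit together there. On each of $\Sigma_1$ and $\Sigma_3$ we obtain two admissible coverings, one from each side.

By Lemma 4.3 these coverings agree after we identify the target spheres by $b$ and reglue the source by $\phi$. The two invariant forms on $S^2\times\mathbb R$ may still differ. Join them by a path $u_s\,ds+\mu_s$ as in Theorem 2.3(i), constant near its ends. If the path is traversed slowly, it defines a contact form on a long cylinder $S^2\times[0,L]$.

Cover this cylinder by $g\times\mathrm{id}$, where $g$ is the common covering. This is transverse, since $u_s\ne0$ at the critical values. Above and below, each level has the characteristic foliation of an invariant structure with the fixed division. Both cylinders are therefore trivial by Theorem 2.3(ii). Insert them at $\Sigma_1$ and $\Sigma_3$.

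We have obtained a transverse covering of closed manifolds. The coordinates (3.1) match along the branch arcs up to conjugation and the sign of $z$. Around a closed branch curve, orientability leaves only the sign, and a gradual rotation of $z$ removes it.

By Theorem 2.3(iii), the source with its lifted structure is contactomorphic to $M$. The target is a cycle of trivial cobordisms of $S^2$. Its gluing maps preserve the orientation and the hemispheres, so they are isotopic to the identity through such maps. Hence the target is contactomorphic to $N_0$.

Proposition 3.3 gives a surjective mapping $f:M\to N_0$. It is Lipschitz and, off finitely many curves, contact with bounded dilatation. Its lift to the universal covers is a quasiregular mapping $Z:\mathbb H\to\mathbb H\setminus\{0\}$.

The cycle (4.3) runs once around $N_0$, which gives (4.2). The image of $Z$ is thus invariant under $\delta_2^{\pm1}$ and projects onto $N_0$. So it is all of $\mathbb H\setminus\{0\}$. ∎

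*Remark.* By (4.2), $d(0,Z(x+iy,t))$ is comparable to $2^x$. The mapping is periodic in $t$, while Proposition 3.1 forbids equivariance under all vertical translations.

## 5. Pull-back of Forms and Cup Products

Let $N$ have a contact form $\alpha$ with Reeb field $R$, and let $f:\mathbb H\to N$ be quasiregular. Put
$$e=\|D_Hf\|,\qquad \lambda=d\alpha(Xf,Yf).$$
Write $f^\sharp$ for the pull-back of forms by the linear map
$$X\mapsto Xf,\qquad Y\mapsto Yf,\qquad T\mapsto\lambda R.$$
Then $f^\sharp\alpha=\lambda\theta$ and $f^\sharp(\alpha\wedge d\alpha)=\lambda^2\,\theta\wedge d\theta$.

For $a,b\in C_c^\infty(\mathbb H)$, we call
$$\zeta=a\,dx+b\,dy+(Ya-Xb)\,\theta$$
a *test form*. It satisfies $d\zeta(X,Y)=0$.

The next lemma says that $f^\sharp$ respects Rumin's complex [23]. For Sobolev exponents above 4 this is a theorem of Kleiner, Müller and Xie [19]. We adapt their mollification argument.

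**Lemma 5.1.** *(i) If $\sigma$ is a smooth 2-form vanishing on $\xi$, and $\psi\in C_c^\infty(\mathbb H)$, then*
$$\int\psi\,f^\sharp d\sigma=-\int d\psi\wedge f^\sharp\sigma .$$

*(ii) If $\omega$ is a smooth 1-form with $d\omega$ vanishing on $\xi$, and $\zeta$ is a test form, then*
$$\int f^\sharp d\omega\wedge\zeta=\int f^\sharp\omega\wedge d\zeta .$$

*Proof.* The integrands depend on $\lambda R$ only modulo $\xi$, so they are independent of the choice of $\alpha$. By a partition of unity applied to $\psi$ and to $(a,b)$, we may work in a Darboux chart with $\alpha=\theta$.

Choose a smooth even bump function $\varphi$ of integral 1, supported in the unit ball. Define, coordinate by coordinate,
$$f_\epsilon(p)=\int f(p\,\delta_\epsilon q)\,\varphi(q)\,dq .$$
Let $w=(1,1,2)$ be the weights of the frame $X,Y,T$. In this frame put
$$(m_\epsilon)_{ij}=\epsilon^{\,w_j-w_i}(Df_\epsilon)_{ij},$$
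where $i$ is the target index.

Left translations and dilations are affine in our coordinates. Hence $m_\epsilon(p)$ is the differential at 0 of the unit-scale mollification of
$$F(q)=\delta_{1/\epsilon}\bigl(f(p)^{-1}f(p\,\delta_\epsilon q)\bigr).$$
At a point of Pansu differentiability, $F$ converges locally uniformly to a graded homomorphism, which mollification leaves unchanged. Therefore
$$m_\epsilon\to\operatorname{diag}(D_Hf,\lambda)\quad\text{almost everywhere}. \tag{5.1}$$

Let $G^2$ be the local maximal function of $e^2$, so that $G\in L^4_{\rm loc}$. The function $q\mapsto d(f(p),f(q))$ vanishes at $p$ and has horizontal gradient at most $Ce$. The Poincaré inequality, summed over dyadic balls about $p$, bounds its quadratic mean on $B(p,\epsilon)$ by $C\epsilon G(p)$. Thus the $i$-th coordinate of $F$ has integral norm at most $CG(p)^{w_i}$ on the unit ball. It follows that
$$|(m_\epsilon)_{ij}|\le CG^{w_i}. \tag{5.2}$$

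We apply dominated convergence using (5.1) and (5.2). Since $\det Df_\epsilon=\det m_\epsilon$, the pull-back of any 3-form converges to its $f^\sharp$-pull-back in $L^1_{\rm loc}$.

A 2-form $\sigma$ vanishing on $\xi$ is divisible by $\theta$. The values of $f_\epsilon^*\sigma$ on $(X,T)$ and $(Y,T)$ are combinations of minors of $m_\epsilon$, bounded by $CG^3$. Its value on $(X,Y)$ is $O(\epsilon G^3)$. Thus $f_\epsilon^*\sigma\to f^\sharp\sigma$ in $L^1_{\rm loc}$.

Finally, $f_\epsilon^*\omega\wedge d\zeta$ involves only the values of $f_\epsilon^*\omega$ on $X$ and $Y$. These converge to the values of $f^\sharp\omega$. Both identities now follow from Stokes' theorem for $f_\epsilon$. ∎

**Theorem 5.2.** *If a closed contact 3-manifold $N$ is elliptic, then*
$$\int_N a_1\wedge a_2\wedge a_3=0$$
*for all closed 1-forms $a_1,a_2,a_3$. In particular, no contact structure on the 3-torus is elliptic.*

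*Proof.* Suppose that the integral is nonzero, and let $f:\mathbb H\to N$ be $K$-quasiregular. We show that $f$ is constant. After passing to a double cover, we have a global contact form $\alpha$. Scale $a_1$ so that the integral equals $\int_N\alpha\wedge d\alpha$.

Any 2-form can be made to vanish on $\xi$ by adding $d(h\alpha)$ for a suitable function $h$. So there are 2-forms $\Omega,\sigma$ on $N$, both vanishing on $\xi$, with
$$\Omega=a_2\wedge a_3+d(h\alpha),\qquad \alpha\wedge d\alpha=a_1\wedge\Omega+d\sigma .$$
On the universal cover write $a_i=du_i$. Then
$$\alpha\wedge d\alpha=d(u_1\Omega+\sigma),\qquad \Omega=d(u_2a_3+h\alpha).$$

Let $v_i$ be the composition of $u_i$ with a lift of $f$. Lemma 5.1 gives
$$\int\psi\lambda^2\,\theta\wedge d\theta=-\int d\psi\wedge\bigl(v_1f^\sharp\Omega+f^\sharp\sigma\bigr), \tag{5.3}$$
$$\int f^\sharp\Omega\wedge\zeta=\int v_2\,f^\sharp a_3\wedge d\zeta . \tag{5.4}$$
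In (5.4) we used $\theta\wedge d\zeta=0$. We are free to add constants to $v_1$ and $v_2$.

The function $\lambda^2$ is comparable to $e^4$, and the horizontal gradients of the $v_i$ are at most $Ce$. The forms $f^\sharp\Omega$ and $f^\sharp\sigma$ are divisible by $\theta$, with coefficients at most $Ce^3$. The constants depend only on $K$ and on the data on $N$.

Put $m(E)=\int_Ee^4$. Given a ball $B=B(p,r)$, replace $f(q)$ by $f(p\,\delta_rq)$. This preserves $K$ and the masses of corresponding sets. Normalize $v_1,v_2$ to have mean zero on $B(0,2)$. By the Poincaré inequality,
$$\|v_i\|_{L^4(B(0,2))}\le C\,m(2B)^{1/4},\qquad i=1,2. \tag{5.5}$$

Fix $\psi\ge0$, equal to 1 on $B(0,1)$ and compactly supported in $B(0,2)$. By (5.3), (5.5) and Hölder's inequality,
$$m(B)\le C\,m(2B\setminus B)^{3/4}\bigl(1+m(2B)^{1/4}\bigr).$$
If $m(\mathbb H)<\infty$, letting $r\to\infty$ gives $m=0$. Then $f$ is constant.

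Suppose now that $m(\mathbb H)=\infty$. We claim that there are balls $B_j$ with
$$A_j:=m(B_j)\to\infty,\qquad m(2B_j)\le CA_j . \tag{5.6}$$
This is Rickman's hunting lemma, and we recall the proof. Every ball of radius $2r$ is covered by a fixed number $D$ of balls of radius $r/2$ centered in it. If $m(2B)>2D\,m(B)$, one of these smaller balls has mass greater than $2m(B)$. Start with a ball of mass at least $j$ and repeat this step whenever possible. The balls stay in a bounded set, which has finite mass, so the process stops. This proves (5.6).

Let $f_j$ and $v_{i,j}$ be the rescaled mappings and normalized functions belonging to $B_j$. The forms
$$\Omega_j=A_j^{-3/4}f_j^\sharp\Omega$$
are bounded in $L^{4/3}(B(0,2))$. The right side of (5.4) involves only the horizontal components of $f_j^\sharp a_3$, so it is $O(A_j^{1/2})$. Hence
$$\int\Omega_j\wedge\zeta=O(A_j^{-1/4})$$
for each test form supported in $B(0,2)$. Since $\Omega_j$ is divisible by $\theta$ and the horizontal part of $\zeta$ is arbitrary, $\Omega_j\to0$ weakly in $L^{4/3}$.

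The functions $A_j^{-1/4}v_{1,j}$ are bounded in $L^4$ together with their horizontal gradients. By Rellich's theorem on $\mathbb H$, a subsequence converges in $L^4$ on the support of $\psi$. Along this subsequence,
$$\int d\psi\wedge v_{1,j}f_j^\sharp\Omega=o(A_j).$$
The other term on the right of (5.3) is $O(A_j^{3/4})$, while the left side is at least $cA_j$. This is a contradiction. ∎

## 6. The Closed Elliptic Manifolds

A contact 3-manifold is orientable, so only orientable manifolds need to be considered.

**Theorem 6.1.** *A closed connected orientable 3-manifold has an elliptic contact structure if and only if it admits one of the geometries $S^3$, $S^2\times\mathbb R$, Nil.*

*Proof.* Let $N$ be elliptic. By Theorem 2.2, the growth function of $\pi_1(N)$ is at most $R^5$ along a sequence of radii tending to infinity. Gromov's theorem, in the form due to van den Dries and Wilkie, shows that $\pi_1(N)$ is virtually nilpotent. By geometrization, $N$ has geometry $S^3$, $S^2\times\mathbb R$, $\mathbb E^3$ or Nil. A closed flat manifold is covered by the 3-torus, so Theorem 5.2 excludes $\mathbb E^3$.

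For the converse we use the descriptions in [24]. The isometries of Nil preserve the horizontal planes of $\mathbb H$. So a Nil manifold inherits a contact structure for which its universal covering map is quasiregular.

A spherical manifold is diffeomorphic to $S^3/G$ with $G\subset U(2)$. The Cayley transform $\mathbb H\to S^3$ is conformal, and we compose it with the projection to $S^3/G$.

The closed orientable manifolds with geometry $S^2\times\mathbb R$ are $S^2\times S^1$ and $\mathbb{RP}^3\#\mathbb{RP}^3$. The first is $N_0$, which is elliptic by Theorem 4.4.

For the second, the Cayley transform identifies $\mathbb H\setminus\{0\}$ with $S^3$ minus two antipodal points. The antipodal map $\iota$ is conformal and satisfies $\iota\delta_r\iota=\delta_{1/r}$. Each $\delta_r\iota$ is conjugate to $\iota$ by a dilation, so it has no fixed point. Thus $\iota$ and $\delta_2$ generate an infinite dihedral group acting freely, properly and conformally, with quotient $\mathbb{RP}^3\#\mathbb{RP}^3$. Compose $Z$ with the quotient map. ∎

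*Remarks.* (1) The list differs from the Euclidean one exactly in that Nil replaces $\mathbb E^3$. Fundamental groups with growth of order 0, 1 and 4 occur, but order 3 does not. So the growth condition of Theorem 2.2 is not sufficient.

(2) Theorem 6.1 classifies the underlying manifolds. We do not determine all elliptic contact structures on them. Nor do we decide whether a nonconstant quasiregular mapping $\mathbb H\to\mathbb H$ can omit two points.
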